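\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\tr}{tr}

\title{An Exact Gaussian Reduction for Gibbs Sampling of Censored\\ Multi-Way Nested Data and Other Log-Concave Posteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The convergence rate of a Gibbs sampler can be computed by linear algebra when its target is Gaussian. It is shown that these Gaussian rates govern every strongly log-concave target. For any random-scan Gibbs sampler, with arbitrary overlapping blocks or directions, the spectral gap is at least the smallest gap among the Gaussians whose precision matrix lies in the convex hull of the Hessians of the potential. No constant is lost. The proof rests on a new covariance identity, which sharpens the Brascamp--Lieb variance inequality to an equality by averaging the gradient and the Hessian over a random ellipsoid. For an interval-censored Gaussian vector, the worst-case gap over all data sets is determined exactly: it is the minimum of the Gaussian gaps obtained by observing a subset of the coordinates and leaving the others missing. The result is applied to the latent variables of the Bayesian covariance structure model for multi-way nested data. Samplers are given whose rates are uniform in the data and in the covariance parameters, up to the boundary of positive definiteness, provided that no negative covariance is nested within a positive one. For the remaining sign pattern of a two-way design, every fixed sampler with low-dimensional moves is exponentially slow in the worst case.
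\end{abstract}

\noindent\textbf{Keywords:} Covariance identity $\cdot$ Covariance structure model $\cdot$ Gibbs sampler $\cdot$ interval censoring $\cdot$ log-concavity $\cdot$ multi-way nested design $\cdot$ spectral gap

\section{Introduction}
Binary responses, ordered categories and interval-censored event times are commonly modeled as coarse observations of a latent Gaussian vector. For nested data, Baas, Boucherie and Fox \cite{BBF} developed the Bayesian covariance structure model (BCSM), which gives each level of clustering one covariance parameter of either sign. Their aim was efficient posterior computation for large clusters, including negatively correlated ones. They derived inexpensive Gibbs updates for the latent variables and assessed the sampler by simulation. The cost of an algorithm also depends on the number of updates that it needs, and this was left open. The same question arises whenever a Gaussian model is combined with a non-Gaussian likelihood. The available answers are reviewed first.

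\subsection*{Limits of existing convergence theory}
First, exact rates are mainly known for Gaussian targets. In that case the slowest function is linear, and the rate for any choice of blocks is an eigenvalue \cite{Amit,RS}. This underlies the analysis of multigrid Monte Carlo \cite{GS} and of samplers for nested and crossed random effects \cite{ZR,PRZ}. For a non-Gaussian target, the Gaussian with the same covariance matrix serves as a guide for tuning \cite{CLR}, but it only bounds the spectral gap from above.

Second, the sharp non-Gaussian theory concerns particular families of moves. Ascolani, Lavenant and Zanella \cite{ALZ} proved entropy contraction under strong log-concavity for disjoint blocks, allowing nonsmooth convex terms that separate over the blocks, and also for hit-and-run. See \cite{Power} for nonuniform selection probabilities and \cite{AZ} for probit regression. Recent spectral gap bounds for hit-and-run and coordinate updates are given in \cite{KV,LO}. Arbitrary overlapping blocks are treated in \cite{BCLM,CS} for Gaussian fields, spheres and permutations. To the best of our knowledge, no sharp result covers arbitrary overlapping moves together with a general log-concave likelihood.

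Third, the general bounds depend on a condition number or on the shape of the support. The condition number of a BCSM diverges as a negative covariance parameter approaches its lower bound, and single-site updating does become arbitrarily slow there. A remedy must move several variables jointly, and therefore requires a theory for such moves under hard constraints.

\subsection*{Covariance identities}
The approach taken here is to express all covariances under the target through Gaussian covariance matrices. For a density proportional to $e^{-U}$, the Brascamp--Lieb inequality \cite{BL} bounds $\Var f$ by $\E[\nabla f^\top(\nabla^2U)^{-1}\nabla f]$. An inequality does not suffice for the present purpose, because a spectral gap requires an upper bound for one variance and lower bounds for others. The Helffer--Sj\"ostrand formula \cite{HS} is exact, but involves the inverse of a differential operator. For Gaussian measures there is an exact formula with a matrix in place of that operator \cite{HPS}. This formula is extended below to strongly log-concave measures.

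Several earlier ideas enter the construction. Passing to the sum and difference of two independent copies is the duplication device of Ginibre \cite{Ginibre}. Two further copies are then added and compensated by a determinant. This was suggested by Royen's proof of the Gaussian correlation inequality \cite{Royen}, and it is a form of dimensional reduction in the sense of \cite{PS,BI}. The integration by parts in the proof is close to Fathi's construction of Stein kernels from Hessians \cite{Fathi}.

\subsection*{Contributions}
First, the identity
\[
\Cov(f,g)=\E\big[\av{\nabla f}^\top\av{\nabla^2U}^{-1}\av{\nabla g}\big]
\]
is proved for every strongly convex $U\in C^2$, where $\av{\cdot}$ is an average over a random ellipsoid (Theorem \ref{thm:identity}). For a censored Gaussian vector, the middle matrix can be replaced by the conditional covariance matrix given a random subset of the coordinates (Theorem \ref{thm:deletion}).

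Second, the spectral gap of every random-scan Gibbs sampler is bounded below by the corresponding Gaussian gaps (Theorem \ref{thm:gap}). For interval censoring, and for convex likelihood terms with given curvature bounds, this determines the worst-case gap exactly. The same holds for maximal correlations, and hence for data augmentation.

Third, the result is applied to the BCSM. If the covariance parameters are nonpositive, then resampling two of the $n$ latent variables at a time has gap at least $2/(n(n-1))$ for every design and all data, and this is optimal (Theorem \ref{thm:negative}). Mixed signs are treated in Theorem \ref{thm:mixed}.

Section \ref{sec:model} introduces the models and samplers. Section \ref{sec:post} contains the general results, and Section \ref{sec:app} applies them to nested data. Section \ref{sec:disc} discusses their scope. The longer proofs are in the appendices.

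\section{The BCSM with Censored Observations}\label{sec:model}
In the BCSM, the latent vector of one top-level cluster is $Z\sim N(\mu,\Sigma)$ in $\R^n$, with
\begin{equation}\label{eq:bcsm}
\Sigma=\tau_0I+\sum_{q=1}^Q\tau_qN_qN_q^\top\succ0,
\end{equation}
where $N_q$ is the incidence matrix of factor $q$. The data reveal that $Z$ belongs to a box $\Omega=\Omega_1\times\dots\times\Omega_n$. Each $\Omega_i$ is an interval of positive length, possibly unbounded. Given the parameters, the posterior of $Z$ is $N(\mu,\Sigma)$ restricted to $\Omega$.

\subsection{Nested Design Notation}
In a balanced nested design there are $m_q=n/s_q$ clusters of size $s_q$ at level $q$, where $s_0=1$, $s_Q=n$ and $s_{q+1}/s_q\ge2$. The indicator vector of a cluster $A$ is $\one_A$. Let $M_q$ be the orthogonal projection onto the vectors that are constant on level-$q$ clusters, and let $M_{Q+1}=0$. Then
\begin{equation}\label{eq:spectral}
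\Sigma=\sum_{q=0}^Qv_q(M_q-M_{q+1}),\qquad v_q=\tau_0+\sum_{r=1}^qs_r\tau_r,
\end{equation}
and positive definiteness means that all $v_q>0$ \cite[Theorem 1]{BBF}.

\subsection{Log-Concave Observations}
A larger class of posteriors is handled by the same argument. Fix $\mu$, any $\Sigma\succ0$, nonzero vectors $a_1,\dots,a_K\in\R^n$ and bounds $u_1,\dots,u_K\in(0,\infty]$. Let $\mathcal P$ be the class of probability measures
\begin{equation}\label{eq:class}
\pi(dz)\propto\exp\Big(-\tfrac12(z-\mu)^\top\Sigma^{-1}(z-\mu)-\sum_{k=1}^KV_k(a_k^\top z)\Big)dz .
\end{equation}
If $u_k<\infty$, then $V_k\in C^2$ and $0\le V_k''\le u_k$. If $u_k=\infty$, then $V_k:\R\to(-\infty,\infty]$ is any lower semicontinuous convex function. Logistic, probit and Poisson mixed models with given variance components are covered by $u_k=1/4$, $1$ and $\infty$, respectively. The \emph{censoring case} is $K=n$, $a_k=e_k$ and $u_k=\infty$; it includes all boxes.

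For $J\subset\{1,\dots,K\}$, let $\Sigma^J$ be the conditional covariance matrix of a $N(\mu,\Sigma)$ vector $Z$ after observing $a_k^\top Z$, $k\in J$, with independent normal errors of variance $1/u_k$. That is,
\begin{equation}\label{eq:SJ}
x^\top\Sigma^Jx=\min_{\lambda\in\R^J}\Big\{\Big(x-\sum_{k\in J}\lambda_ka_k\Big)^\top\Sigma\Big(x-\sum_{k\in J}\lambda_ka_k\Big)+\sum_{k\in J}\frac{\lambda_k^2}{u_k}\Big\}.
\end{equation}
For finite bounds, $\Sigma^J=(\Sigma^{-1}+\sum_{k\in J}u_ka_ka_k^\top)^{-1}$. In the censoring case, $\Sigma^J$ is the Schur complement of $\Sigma_{JJ}$ padded with zeros, and
\begin{equation}\label{eq:SJdual}
x^\top\Sigma^Jx=\max\{2x^\top z-z^\top\Sigma^{-1}z:\ z_J=0\}.
\end{equation}

\subsection{Gibbs Samplers and Their Gaussian Rates}
A \emph{Gibbs sampler} consists of subspaces $E_1,\dots,E_B$ of $\R^n$ and probabilities $\alpha_1,\dots,\alpha_B$. It selects $b$ with probability $\alpha_b$ and replaces $z$ by a draw from the conditional distribution of $\pi$ on $z+E_b$. The subspaces may overlap and need not be spanned by coordinate vectors. With $P_b$ the orthogonal projection onto $E_b^\perp$, the spectral gap is
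\[
\Gap(\pi)=\inf_{f\in L^2(\pi),\ \Var f>0}\frac{\sum_b\alpha_b\,\E\Var(f\mid P_bZ)}{\Var f}.
\]
The transition operator is an average of orthogonal projections, so its norm on centered functions is $1-\Gap(\pi)$. In particular, $\Gap(\pi)^{-1}$ bounds the order of the number of updates per effective sample.

For a positive semidefinite matrix $C$, define
\begin{equation}\label{eq:gamma}
r_b(x;C)=\min_{w\perp E_b}(x-w)^\top C(x-w),\qquad
\gamma(C)=\inf_{x^\top Cx>0}\frac{\sum_b\alpha_br_b(x;C)}{x^\top Cx},
\end{equation}
and put $\gamma(0)=1$. Each $r_b(\cdot;C)$ is a quadratic form, so $\gamma(C)$ is a generalized eigenvalue. For $C\succ0$ it is the classical gap of the sampler for $N(0,C)$. Since $r_b(x;\cdot)$ is an infimum of continuous functions and $\gamma\le1$, the function $\gamma$ is upper semicontinuous. Testing the gap on linear functions gives the known upper bound
\begin{equation}\label{eq:upper}
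\Gap(\pi)\le\gamma(\Cov_\pi Z).
\end{equation}

\section{Posterior Computation}\label{sec:post}
An exact formula for covariances is presented first. It is then used to obtain a lower bound that complements \eqref{eq:upper}.

\subsection{A Covariance Identity}
Let $\sigma$ be the uniform probability measure on the unit sphere of $\R^3$. For $s\in\R^n$, $Y\in\R^{n\times3}$ and a continuous function $h$ on $\R^n$ with scalar, vector or matrix values, write
\[
\av h=\av h(s,Y)=\int h(s+Y\theta)\,\sigma(d\theta).
\]
The space $C_b^1$ consists of the bounded functions with bounded continuous gradient. The next two theorems are proved in Appendices \ref{app:regular} and \ref{app:limit}.

\begin{theorem}\label{thm:identity}
Let $\pi\propto e^{-U}$, where $U\in C^2(\R^n)$ and $\nabla^2U\succeq cI$ for some $c>0$. There is a random pair $(S,Y)$ such that $S+Y\theta\sim\pi$ for every unit vector $\theta$, and
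\begin{equation}\label{eq:identity}
\Cov_\pi(f,g)=\E\big[\av{\nabla f}^\top\av{\nabla^2U}^{-1}\av{\nabla g}\big]\qquad\text{for all }f,g\in C_b^1,
\end{equation}
with the averages evaluated at $(S,Y)$.
\end{theorem}

The law of $(S,Y)$ does not depend on $f$ and $g$, and for smooth $U$ with bounded higher derivatives it has the explicit density \eqref{eq:lift}. The map $(x,H)\mapsto x^\top H^{-1}x$ is convex, so Jensen's inequality turns \eqref{eq:identity} into the Brascamp--Lieb inequality.

\begin{theorem}\label{thm:deletion}
For every $\pi\in\mathcal P$ there is a random triple $(S,Y,J)$, with $J\subset\{1,\dots,K\}$, such that $S+Y\theta\sim\pi$ for every unit vector $\theta$, and
\begin{equation}\label{eq:deletion}
\Cov_\pi(f,g)=\E\big[\av{\nabla f}^\top\Sigma^J\av{\nabla g}\big]\qquad\text{for all }f,g\in C_b^1.
\end{equation}
\end{theorem}

\begin{Remark}[Censoring as Random Deletion]
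Applying \eqref{eq:deletion} to $R\tanh(x^\top z/R)$ and letting $R\to\infty$ gives $\Cov_\pi Z=\E\,\Sigma^J$. In the censoring case, the observed information for $\mu$ is therefore
\[
\Sigma^{-1}-\Sigma^{-1}(\Cov_\pi Z)\Sigma^{-1}=\E\big[(\Sigma_{JJ})^{-1}\big],
\]
where the inverse on the right is padded with zeros. Interval-censored data thus carry the same information about the mean as exact data from which a random set of coordinates has been deleted.
\end{Remark}

\subsection{Convergence Rates}
For matrices $L_1,L_2$ with $n$ columns, let $\rho_\pi$ be the maximal correlation under $\pi$, that is, the supremum of the correlations between square-integrable functions of $L_1Z$ and of $L_2Z$. Let $\rho(C)$ be the largest canonical correlation between $L_1Z$ and $L_2Z$ when $Z$ has covariance matrix $C$, with value zero if either vector is constant. The alternating two-block sampler, and hence data augmentation, converges at rate $\rho_\pi^2$ \cite{LWK}. The main result is the following.

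\begin{theorem}\label{thm:gap}
Fix any Gibbs sampler and any $L_1,L_2$.
\begin{enumerate}
\item[(i)] Let $\pi$ be as in Theorem \ref{thm:identity}, and let $\mathcal H$ be the convex hull of $\{\nabla^2U(z):z\in\R^n\}$. Then
\[
\Gap(\pi)\ge\inf_{H\in\mathcal H}\gamma(H^{-1}),\qquad \rho_\pi\le\sup_{H\in\mathcal H}\rho(H^{-1}).
\]
\item[(ii)] For the class \eqref{eq:class},
\[
\inf_{\pi\in\mathcal P}\Gap(\pi)=\min_J\gamma(\Sigma^J),\qquad \sup_{\pi\in\mathcal P}\rho_\pi=\max_J\rho(\Sigma^J).
\]
In the censoring case, the same values are obtained when $\pi$ ranges only over the restrictions of $N(\mu,\Sigma)$ to boxes.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $C=\av{\nabla^2U}^{-1}$ in case (i), so that $C^{-1}\in\mathcal H$, and let $C=\Sigma^J$ in case (ii). Denote the claimed lower bound for the gap by $\gamma_*$, so that $\gamma(C)\ge\gamma_*$.

Take $f,h\in C_c^\infty(\R^n)$ and put $g(z)=h(P_bz)$. The gradient of $g$ lies in $E_b^\perp$ at every point, and hence so does $\av{\nabla g}$. By the covariance identity,
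\[
\Var(f-g)=\E\big[(\av{\nabla f}-\av{\nabla g})^\top C(\av{\nabla f}-\av{\nabla g})\big]\ge\E\,r_b(\av{\nabla f};C).
\]
Such functions $g$ are dense among the square-integrable functions of $P_bZ$. The infimum of the left side over $h$ is therefore $\E\Var(f\mid P_bZ)$. Summing over $b$ and using the identity once more,
\[
\sum_b\alpha_b\,\E\Var(f\mid P_bZ)\ge\E\sum_b\alpha_br_b(\av{\nabla f};C)\ge\gamma_*\,\E\big[\av{\nabla f}^\top C\av{\nabla f}\big]=\gamma_*\Var f.
\]
By density, this holds for all $f\in L^2(\pi)$.

Next, let $f$ and $g$ be $C_c^\infty$ functions of $L_1z$ and $L_2z$. Then $\av{\nabla f}$ and $\av{\nabla g}$ lie in the row spaces of $L_1$ and $L_2$, and
\[
\av{\nabla f}^\top C\av{\nabla g}\le\rho(C)\big(\av{\nabla f}^\top C\av{\nabla f}\big)^{1/2}\big(\av{\nabla g}^\top C\av{\nabla g}\big)^{1/2}.
\]
Taking expectations, the Cauchy--Schwarz inequality and density give the upper bounds for $\rho_\pi$.

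It remains to prove sharpness in (ii). Fix $J$ and set $V_k=0$ for $k\notin J$. For $k\in J$, set $V_k(t)=u_kt^2/2$ if $u_k<\infty$, and impose the constraint $|a_k^\top z|\le\varepsilon$ if $u_k=\infty$. The resulting $\pi_\varepsilon$ is a Gaussian law conditioned on these constraints. Under that Gaussian law, $Z$ is an affine function of the constrained linear forms plus an independent residual with covariance matrix $\Sigma^J$. Hence $\Cov_{\pi_\varepsilon}Z\to\Sigma^J$. By \eqref{eq:upper} and upper semicontinuity, $\limsup\Gap(\pi_\varepsilon)\le\gamma(\Sigma^J)$. Similarly, $\rho_{\pi_\varepsilon}\ge\rho(\Cov_{\pi_\varepsilon}Z)$, and $\rho(\cdot)$ is lower semicontinuous. In the censoring case, each $\pi_\varepsilon$ is the restriction of $N(\mu,\Sigma)$ to a box.
\end{proof}

\begin{Remark}[Pointwise Conditions]
Any convex condition on the Hessian passes to $\mathcal H$. For example, suppose that $\ell(z)H_0\preceq\nabla^2U(z)\preceq\kappa\,\ell(z)H_0$ for a fixed $H_0\succ0$ and some positive function $\ell$. Then \eqref{eq:gamma} gives $\Gap(\pi)\ge\gamma(H_0^{-1})/\kappa$ for \emph{every} Gibbs sampler. As a second example, take $B$ disjoint coordinate blocks with equal probabilities, and let $D(H)$ be the block-diagonal part of $H$. Then $\sum_br_b(x;H^{-1})=x^\top D(H)^{-1}x$, so the pointwise condition $\nabla^2U\succeq\lambda D(\nabla^2U)$ gives $\Gap(\pi)\ge\lambda/B$. For $C^2$ potentials, this contains the spectral gap bound of \cite{ALZ}.
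\end{Remark}

\begin{Remark}[Collapsed Samplers]
The covariance identities pass from $Z$ to any linear image $LZ$, with $C$ replaced by $LCL^\top$. The proof of Theorem \ref{thm:gap} therefore also bounds the gap of samplers in which some variables have been integrated out.
\end{Remark}

\section{Application to Interval-Censored Nested Data}\label{sec:app}
Throughout this section, $\pi$ is the posterior of the latent vector of the BCSM. For a given sampler, let $\Gamma(\tau)$ be the infimum of $\Gap(\pi)$ over all boxes. By Theorem \ref{thm:gap},
\begin{equation}\label{eq:Gamma}
\Gamma(\tau)=\min_{J\subset\{1,\dots,n\}}\gamma(\Sigma^J),
\end{equation}
whatever the mean $\mu$. All that remains is linear algebra.

Consider first the single-site updates of \cite{BBF}, in random order, for a balanced design. The diagonal entries of $\Sigma^{-1}$ are equal, so $r_i(x;\Sigma^J)=nx_i^2/\tr\Sigma^{-1}$ for $i\notin J$, and it is zero for $i\in J$. Thus $\gamma(\Sigma^J)^{-1}=\lambda_{\max}(\Sigma^J)\tr\Sigma^{-1}$ for every proper subset $J$. This is largest for $J=\emptyset$, which gives
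\[
\Gamma(\tau)^{-1}=\Big(\max_qv_q\Big)\sum_{q=0}^Q\frac{m_q-m_{q+1}}{v_q},\qquad m_{Q+1}=0,
\]
in agreement with \cite{ALZ}. For fixed $\tau_0$, this diverges whenever another covariance parameter tends to its lower bound or to infinity. The following two facts are used to construct samplers without this defect.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item[(a)] If $C\succeq\sum_\ell g_\ell g_\ell^\top$, then $r_b(x;C)\ge\sum_{\ell:\,g_\ell\in E_b}(g_\ell^\top x)^2$. For $g\neq0$, $\gamma(gg^\top)=\sum_{b:\,g\in E_b}\alpha_b$.
\item[(b)] Let $\Sigma\succ0$ have nonpositive off-diagonal entries. Then every $\Sigma^J$ has nonpositive off-diagonal entries, and is a sum of matrices $gg^\top$ in which $g$ has at most two nonzero entries.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $w\perp E_b$ and $g_\ell\in E_b$, then $g_\ell^\top(x-w)=g_\ell^\top x$, which gives the inequality. If $g\notin E_b$, then some $w\perp E_b$ has $g^\top w=g^\top x$, so $r_b(x;gg^\top)=0$.

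(b) Eliminating coordinate $k$ changes $\Sigma_{ij}$ to $\Sigma_{ij}-\Sigma_{ik}\Sigma_{kj}/\Sigma_{kk}$, which remains nonpositive for $i\ne j$. Let $C$ be the nonzero block of $\Sigma^J$. A positive definite matrix with nonpositive off-diagonal entries has an entrywise nonnegative inverse \cite[Chapter 6]{BP}, so $c=C^{-1}\one$ has positive entries. Comparing entries gives
\[
C=\sum_{i<j}|C_{ij}|c_ic_j\Big(\frac{e_i}{c_i}-\frac{e_j}{c_j}\Big)\Big(\frac{e_i}{c_i}-\frac{e_j}{c_j}\Big)^\top+\sum_i\frac{e_ie_i^\top}{c_i}.\qedhere
\]
\end{proof}

\subsection{Negative Covariance Parameters}
The design in the next theorem may be unbalanced, and its factors may be nested or crossed.

\begin{theorem}\label{thm:negative}
Let $n\ge2$ and $\tau_1,\dots,\tau_Q\le0$ in \eqref{eq:bcsm}. Consider a sampler that updates blocks of coordinates, and let $\alpha_*$ be the minimum over $i\ne j$ of the probability that the selected block contains both $i$ and $j$. Then $\Gamma(\tau)\ge\alpha_*$. For a balanced nested design, the infimum of $\Gamma(\tau)$ over these parameters equals $\alpha_*$.
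\end{theorem}

\begin{proof}
By Lemma \ref{lem:algebra}(b), $\Sigma^J=\sum_\ell g_\ell g_\ell^\top$, where each $g_\ell$ lies in the selected subspace with probability at least $\alpha_*$. Part (a) gives $\gamma(\Sigma^J)\ge\alpha_*$, and \eqref{eq:Gamma} applies.

For sharpness, take $\tau_0=1$, $\tau_1=\dots=\tau_{Q-1}=0$ and $\tau_Q\downarrow-1/n$. Then $\Sigma^{-1}=I+t\one\one^\top$ with $t\to\infty$. If $J$ is the complement of $\{i,j\}$, then $\Sigma^J\to\frac12(e_i-e_j)(e_i-e_j)^\top$. The claim follows from part (a) and the upper semicontinuity of $\gamma$.
\end{proof}

In particular, updating a uniformly chosen pair from its bivariate truncated normal distribution has gap at least $2/(n(n-1))$, however close $\Sigma$ is to a singular matrix. By averaging over pairs, blocks of size at most $k$ have $\alpha_*\le k(k-1)/(n(n-1))$. Uniformly chosen blocks of size $k$ are therefore minimax. The constant $\alpha_*$ is the one that appears for the sphere and the symmetric group in \cite{BCLM,CS}.

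\begin{Remark}[Sign Preservation Given the Data]
Under the assumptions of Theorem \ref{thm:negative}, let $f,g\in C_b^1$ be nondecreasing functions of disjoint sets of coordinates. Lemma \ref{lem:algebra}(b) makes the integrand in \eqref{eq:deletion} nonpositive, so $\Cov_\pi(f,g)\le0$. The negative association of negatively correlated normal variables \cite{JP} thus survives conditioning on any box.
\end{Remark}

\subsection{Covariance Parameters of Both Signs}
Positive covariance calls for moves of whole clusters, as in multigrid Monte Carlo \cite{GS}. For a balanced nested design, define the \emph{cluster sampler} as follows. Select a level $q\in\{0,\dots,Q\}$ uniformly, select two level-$q$ clusters $A,A'$ independently and uniformly, and update along the span of $\one_A$ and $\one_{A'}$. Each step requires one draw from a normal distribution restricted to an interval or a rectangle.

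\begin{theorem}\label{thm:mixed}
Consider a balanced nested design.
\begin{enumerate}
\item[(i)] Suppose that $\tau_1,\dots,\tau_p\ge0\ge\tau_{p+1},\dots,\tau_Q$ for some $p\in\{0,\dots,Q\}$. Then the cluster sampler satisfies
\[
\Gamma(\tau)\ge\frac1{32(Q+1)n^3}.
\]
\item[(ii)] Let $Q=2$. Every fixed Gibbs sampler whose subspaces have dimension at most $k$ satisfies
\[
\inf_{\tau:\ \tau_1<0<\tau_2}\Gamma(\tau)\le2^k\,s_1^{-m_1}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is proved in Appendix \ref{app:cluster}. For (ii), take $v_0=v_2=1$ and $v_1=\varepsilon<1$. Then $\tau_1<0<\tau_2$ and $\Sigma^{-1}=I+(\varepsilon^{-1}-1)(M_1-M_2)$. Let $T$ contain exactly one unit from each level-one cluster, and let $J$ be its complement. A vector supported on $T$ is annihilated by $M_1-M_2$ if and only if it is a multiple of $\one_T$. By \eqref{eq:SJdual}, $\Sigma^J\to\one_T\one_T^\top/m_1$ as $\varepsilon\to0$. The infimum is therefore at most $\sum_{b:\,\one_T\in E_b}\alpha_b$. A vector in a subspace of dimension at most $k$ is determined by at most $k$ fixed coordinates, so each $E_b$ contains at most $2^k$ vectors $\one_T$. Averaging over the $s_1^{m_1}$ choices of $T$ completes the proof.
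\end{proof}

For two-way designs, Theorem \ref{thm:mixed} settles all four sign patterns. In the stent trial analyzed in \cite{BBF}, each treatment arm forms a balanced design, the within-patient covariance $\tau_1$ is estimated to be positive, and the sign of $\tau_2$ is under test. Part (i) covers all $\tau_1\ge0$ and the entire admissible range of $\tau_2$. It also covers unbalanced designs that are completed to balanced ones as in \cite{BBF}, since an added unit simply has $\Omega_i=\R$.

\section{Discussion}\label{sec:disc}
The spectral gap of a Gibbs sampler for a strongly log-concave posterior has been reduced to a family of Gaussian problems. For interval-censored data the reduction is exact in the worst case, and the relevant Gaussian problems are missing-data patterns. Blocking schemes and parameterizations can therefore be compared, with a guarantee for all data, by studying Schur complements. The minimum in \eqref{eq:Gamma} has exponentially many terms, so some structure is needed to evaluate it, as in Section \ref{sec:app}. Typical data may be much more favorable than the worst case, and the exponent in Theorem \ref{thm:mixed}(i) is not claimed to be optimal.

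\subsection{Unknown Covariance Parameters}
The joint posterior of $Z$ and $\tau$ is in general not log-concave, and its mixing is not settled here. Uniformity in $\tau$ does, however, control the cost of the latent-variable step. Consider an ideal chain that, with equal probabilities, makes a reversible update of the parameters or redraws $Z$ exactly given the parameters. Let $\delta$ be its gap. Suppose that the exact draw is replaced by one step of a sampler whose gap is at least $\gamma_*\le1$ for all parameter values in the support of the prior. The Dirichlet form then decreases by at most the factor $\gamma_*$, so the new chain has gap at least $\gamma_*\delta$. Theorems \ref{thm:negative} and \ref{thm:mixed}(i) supply such a constant on their sign regions, whereas single-site updating has none.

\subsection{Other Scans and Distances}
The exact results concern random scans and convergence in $L^2$. No entropy contraction is claimed, and for disjoint blocks the entropy bound of \cite{ALZ} is a stronger type of conclusion. A deterministic sweep inherits a bound with a polynomial loss by a standard argument. Let $\alpha_b=1/B$, let $f_0$ be centered, and put $f_b=\E[f_{b-1}\mid P_bZ]$. Then
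\[
\E\Var(f_0\mid P_bZ)\le\|f_0-f_b\|^2\le b\big(\|f_0\|^2-\|f_B\|^2\big),
\]
and summation gives $\|f_B\|^2\le\big(1-2\Gap(\pi)/(B+1)\big)\|f_0\|^2$.

\appendix

\section{The Covariance Identity for Regular Potentials}\label{app:regular}
Call $U$ \emph{regular} if it is smooth, $\nabla^2U\succeq cI$ for some $c>0$, and each derivative of order at least two is bounded. Theorem \ref{thm:identity} is proved here for such $U$. Denote the columns of $Y$ by $y_1,y_2,y_3$, and write $\partial_{k\nu}=\partial/\partial Y_{k\nu}$. Define
\[
\Phi(s,Y)=2\int\big[U(s+Y\theta)+(Y\theta)^\top\nabla U(s+Y\theta)\big]\sigma(d\theta),\qquad H=\av{\nabla^2U},\qquad C=H^{-1}.
\]
The pair $(S,Y)$ is given the density proportional to
\begin{equation}\label{eq:lift}
m(s,Y)=e^{-\Phi(s,Y)}\det H(s,Y).
\end{equation}
The functions $\Phi$, $H$ and $m$ are unchanged when $Y$ is replaced by $YO$ for an orthogonal $3\times3$ matrix $O$.

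\subsection*{Step 1: Three relations}
For $\nu=1,2,3$,
\begin{gather}
\nabla_{y_\nu}\Phi=2Hy_\nu,\label{eq:A1}\\
\partial_{k\nu}H_{ij}\ \text{ is symmetric in }i,j,k,\label{eq:A2}\\
\Phi(s,(d,0,0))=U(s+d)+U(s-d).\label{eq:A3}
\end{gather}
To prove \eqref{eq:A1}, put $h(\theta)=(\partial_kU)(s+Y\theta)$ for $\theta\in\R^3$. Differentiation gives
\[
\partial_{k\nu}\Phi=2\int\big[2\theta_\nu h+\theta_\nu\,\theta^\top\nabla h\big]d\sigma .
\]
The divergence theorem on the two-dimensional sphere states that $\int(\partial_\nu h-\theta_\nu\,\theta^\top\nabla h)\,d\sigma=2\int\theta_\nu h\,d\sigma$. Hence $\partial_{k\nu}\Phi=2\int\partial_\nu h\,d\sigma=2(Hy_\nu)_k$.

Relation \eqref{eq:A2} holds because $\partial_{k\nu}H_{ij}=\int\theta_\nu(\partial_{ijk}U)(s+Y\theta)\,d\sigma$. For \eqref{eq:A3}, recall that $\theta_1$ is uniform on $[-1,1]$, so the left side equals $\int_{-1}^1\frac{d}{dt}[tU(s+td)]\,dt$.

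Integrating \eqref{eq:A1} along the ray from $0$ to $Y$ gives $\Phi(s,Y)\ge2U(s)+c\sum_\nu|y_\nu|^2$. Thus $m$ is positive and has Gaussian decay. The derivatives of $\Phi$ grow at most polynomially, and $H$, $C$ and their derivatives are bounded. This justifies all differentiations under the integral sign and all integrations by parts below.

\subsection*{Step 2: Integration by parts in one column}
For fixed $i$ and $\nu$,
\[
\sum_j\partial_{j\nu}(C_{ij}\det H)=\det H\sum_{j,k,l}\big(C_{ij}C_{kl}-C_{ik}C_{lj}\big)\partial_{j\nu}H_{kl}=0,
\]
by \eqref{eq:A2} and an exchange of $j$ and $k$ in the second term. Together with \eqref{eq:A1}, this yields $\sum_j\partial_{j\nu}(mC_{ij})=-2mY_{i\nu}$. Consequently,
\begin{equation}\label{eq:stein}
\int y_\nu^\top\xi\;m\,dy_\nu=\frac12\int\sum_{i,j}C_{ij}\,\partial_{j\nu}\xi_i\;m\,dy_\nu
\end{equation}
for every $\R^n$-valued $\xi$ that is continuously differentiable in $y_\nu$ and, together with this derivative, grows at most polynomially.

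\subsection*{Step 3: Removing two columns}
Let $\bar m(s,d)=\int m(s,(d,y_2,y_3))\,dy_2\,dy_3$. It is claimed that
\begin{equation}\label{eq:reduce}
\bar m(s,d)=\text{const}\cdot e^{-U(s+d)-U(s-d)}.
\end{equation}
Let a prime denote the derivative with respect to any one of the $2n$ coordinates of $(s,d)$. Let $\phi_t$ and $W_t$ be the functions $\Phi'$ and $H'$ evaluated at $(s,(d,ty_2,ty_3))$. In this step all integrals against $m$ are over $(y_2,y_3)$, and both $m$ and $C$ are evaluated at $(s,(d,y_2,y_3))$. Then
\begin{equation}\label{eq:mprime}
\bar m'=\int\big(-\phi_1+\tr(CW_1)\big)\,m .
\end{equation}
Differentiating \eqref{eq:A1} for $\nu=2,3$ gives $\nabla_{y_\nu}\Phi'=2H'y_\nu$. Therefore
\[
\frac{d\phi_t}{dt}=2t\sum_{\nu=2,3}y_\nu^\top W_ty_\nu .
\]
Apply \eqref{eq:stein} with $\xi=W_ty_\nu$. The symmetry \eqref{eq:A2} also holds for $H'$, so
\[
\partial_{j\nu}\xi_i=(W_t)_{ij}+t\sum_kY_{k\nu}\,(\partial_{k\nu}H'_{ij})(s,(d,ty_2,ty_3)).
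\]
The sum of these matrices over $\nu=2,3$ is $2W_t+t\,dW_t/dt$. It follows that
\[
\frac d{dt}\int\phi_t\,m=\int\tr\Big(C\Big(2tW_t+t^2\frac{dW_t}{dt}\Big)\Big)m=\frac d{dt}\int t^2\tr(CW_t)\,m .
\]
Integration over $t\in[0,1]$ gives $\int(\phi_1-\phi_0)\,m=\int\tr(CW_1)\,m$. Since $\phi_0$ does not depend on $(y_2,y_3)$, equation \eqref{eq:mprime} becomes $\bar m'=-\phi_0\bar m$. By \eqref{eq:A3}, $\phi_0=(U(s+d)+U(s-d))'$, which proves \eqref{eq:reduce}.

Thus $S+y_1$ and $S-y_1$ are independent with law $\pi$. By rotational invariance, $S+Y\theta\sim\pi$ for every unit vector $\theta$.

\subsection*{Step 4: Rotating the columns}
For $f,g\in C_b^1$, put $F(d)=f(S+d)-f(S-d)$ and $G(d)=g(S+d)-g(S-d)$. In this step $\pi$ as an angle has its usual meaning. Define
\[
\psi(t)=\E\big[F(y_1)\,G(y_1\cos t+y_2\sin t)\big].
\]
By Step 3, $\psi(0)=2\Cov(f,g)$. Since $G$ is odd, $\psi(\pi)=-\psi(0)$. Differentiate $\psi$, rotate the first two columns through the angle $t$, and apply \eqref{eq:stein} to the second column:
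\begin{align*}
\psi'(t)&=\E\big[F(y_1\cos t-y_2\sin t)\,\nabla G(y_1)^\top y_2\big]\\
&=-\tfrac12\sin t\;\E\big[\nabla F(y_1\cos t-y_2\sin t)^\top C\,\nabla G(y_1)\big].
\end{align*}
By rotational invariance, the last expectation equals $\E[\nabla F(Y\theta)^\top C\nabla G(Y\theta')]$ for any unit vectors $\theta,\theta'$ at angle $t$. The angle between two independent draws from $\sigma$ has density $\frac12\sin t$ on $[0,\pi]$. Hence
\[
4\Cov(f,g)=\psi(0)-\psi(\pi)=\E\Big[\Big(\int\nabla F(Y\theta)\,d\sigma\Big)^\top C\Big(\int\nabla G(Y\theta)\,d\sigma\Big)\Big].
\]
Finally, $\nabla F(d)=\nabla f(S+d)+\nabla f(S-d)$ and $\sigma$ is symmetric, so the two inner integrals are $2\av{\nabla f}$ and $2\av{\nabla g}$. This proves \eqref{eq:identity}. \qed

\section{General Potentials and Hard Constraints}\label{app:limit}
Both proofs use the following observation. Suppose that $\pi_\varepsilon\to\pi$ weakly and that $S_\varepsilon+Y_\varepsilon\theta\sim\pi_\varepsilon$ for every unit vector $\theta$. The pair $(S_\varepsilon,Y_\varepsilon)$ is a linear function of the six vectors $S_\varepsilon\pm Y_\varepsilon e_\nu$, so its laws are tight along any sequence $\varepsilon\to0$. A subsequential limit $(S,Y)$ satisfies $S+Y\theta\sim\pi$ for every $\theta$. Moreover, for $f\in C_b^1$ the average $\av{\nabla f}$ is a bounded continuous function of $(s,Y)$.

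The Moreau envelope of a lower semicontinuous proper convex function $V$ is
\[
V^\varepsilon(z)=\min_w\{V(w)+|z-w|^2/(2\varepsilon)\}.
\]
It is convex, has a $1/\varepsilon$-Lipschitz gradient, and increases pointwise to $V$ as $\varepsilon\downarrow0$.

\begin{proof}[Proof of Theorem \ref{thm:identity}]
The minimizer $w_\varepsilon=(\mathrm{id}+\varepsilon\nabla U)^{-1}$ is continuously differentiable and tends to the identity locally uniformly. Also,
\[
\nabla^2U^\varepsilon=\big(\nabla^2U(w_\varepsilon)^{-1}+\varepsilon I\big)^{-1}.
\]
This matrix lies between $c(1+\varepsilon c)^{-1}I$ and $\varepsilon^{-1}I$, and converges locally uniformly to $\nabla^2U$. Convolve $U^\varepsilon$ with a smooth symmetric probability kernel of sufficiently small compact support. The result is a regular potential $U_\varepsilon$, with $U_\varepsilon\to U$ and $\nabla^2U_\varepsilon\to\nabla^2U$ locally uniformly. For $\varepsilon\le1$, Jensen's inequality gives $U_\varepsilon\ge U^1$, which is strongly convex. Hence $\pi_\varepsilon\propto e^{-U_\varepsilon}$ converges to $\pi$ in total variation.

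Apply Appendix \ref{app:regular} to $U_\varepsilon$. The integrands $\av{\nabla f}^\top\av{\nabla^2U_\varepsilon}^{-1}\av{\nabla g}$ are continuous, uniformly bounded and locally uniformly convergent. The identity therefore passes to the subsequential limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deletion}]
If $u_k=\infty$, replace $V_k$ by its Moreau envelope and put $u_k^\varepsilon=1/\varepsilon$. Otherwise keep $V_k$ and put $u_k^\varepsilon=u_k$. Then convolve with a smooth symmetric probability kernel supported in $[-\varepsilon,\varepsilon]$, which changes the function by at most $u_k^\varepsilon\varepsilon^2/2$. The resulting functions have second derivatives in $[0,u_k^\varepsilon]$, converge pointwise to $V_k$, and have a common affine minorant for $\varepsilon\le1$. The corresponding potential $U_\varepsilon$ in \eqref{eq:class} is regular, and $\pi_\varepsilon\to\pi$ in total variation by dominated convergence. Its averaged Hessian has the form
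\[
\av{\nabla^2U_\varepsilon}=\Sigma^{-1}+\sum_k\kappa_ka_ka_k^\top,\qquad0\le\kappa_k\le u_k^\varepsilon .
\]
For any $H\succ0$,
\[
(H+\kappa aa^\top)^{-1}=H^{-1}-\frac{\kappa}{1+\kappa\,a^\top H^{-1}a}\,H^{-1}aa^\top H^{-1},
\]
and the scalar coefficient is increasing in $\kappa$. For $\kappa\in[0,u]$, this inverse is thus a convex combination of its values at $\kappa=0$ and $\kappa=u$, with weights that are continuous in $(H,\kappa)$. Applying this for $k=1,\dots,K$ in turn writes $\av{\nabla^2U_\varepsilon}^{-1}$ as a convex combination of the matrices
\[
\Sigma_\varepsilon^J=\Big(\Sigma^{-1}+\sum_{k\in J}u_k^\varepsilon a_ka_k^\top\Big)^{-1}.
\]
Given $(S_\varepsilon,Y_\varepsilon)$, draw $J_\varepsilon$ according to these weights. Appendix \ref{app:regular} then gives \eqref{eq:deletion} for $\pi_\varepsilon$, with $\Sigma_\varepsilon^{J_\varepsilon}$ as the middle matrix. By \eqref{eq:SJ}, $\Sigma_\varepsilon^J\to\Sigma^J$ for each of the finitely many sets $J$. A subsequential limit of $(S_\varepsilon,Y_\varepsilon,J_\varepsilon)$ has the required properties.
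\end{proof}

\section{Convergence of the Cluster Sampler}\label{app:cluster}
Theorem \ref{thm:mixed}(i) is proved by a stable decomposition over the levels, a standard technique for subspace correction methods \cite{Xu}. The sign assumption means that $v_0\le\dots\le v_p\ge\dots\ge v_Q$. Fix $J$, and call a cluster \emph{touched} if it meets $J$. For $q\le p$, let $\mathcal L_q$ be the space of vectors that are constant on level-$q$ clusters and vanish on the touched ones. Thus $\mathcal L_0=\{z:z_J=0\}$ and $\mathcal L_{q+1}\subset\mathcal L_q$. Define
\[
R=\sum_{r>p}\Big(\frac1{v_r}-\frac1{v_{r-1}}\Big)M_r,\qquad R_q=\frac I{v_q}+R,\qquad
x^\top C_qx=\max_{w\in\mathcal L_q}\{2x^\top w-w^\top R_qw\}.
\]
On the range of $M_r-M_{r+1}$, the matrix $R$ acts as $0$ if $r\le p$ and as $v_r^{-1}-v_p^{-1}$ if $r>p$. By \eqref{eq:spectral}, $0\preceq R\preceq\Sigma^{-1}$, and $\Sigma^{-1}\preceq R_q$ on the range of $M_q$. Comparison with \eqref{eq:SJdual} gives $C_q\preceq\Sigma^J$.

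\subsection*{Step 1: The moves at one level}
Regard the level-$q$ clusters as the units of a smaller balanced design. In these coordinates, the eigenvalues of $R_q$ are nondecreasing along the hierarchy. Its inverse is therefore a nested covariance matrix with nonpositive covariance parameters above the unit level, and $C_q$ arises from this inverse by eliminating the touched clusters. By Lemma \ref{lem:algebra}(b), $C_q$ is a sum of matrices $gg^\top$, where each $g$ lies in the span of two level-$q$ indicator vectors. Level $q$ and those two clusters are selected with probability at least $1/((Q+1)m_q^2)$. Lemma \ref{lem:algebra}(a), applied separately to the moves at each level, gives
\begin{equation}\label{eq:C1}
\sum_b\alpha_br_b(x;\Sigma^J)\ge\frac1{Q+1}\sum_{q=0}^p\frac{x^\top C_qx}{m_q^2}.
\end{equation}

\subsection*{Step 2: Decomposition over the levels}
Let $z\in\mathcal L_0$ with $z^\top\Sigma^{-1}z\le1$. For $1\le q\le p$, equation \eqref{eq:spectral} gives $|z-M_qz|^2\le v_{q-1}$. It also gives $|z|^2\le v_p$. Let $\bar z_A$ denote the mean of $z$ over $A$. Since $z$ vanishes somewhere in each touched cluster,
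\begin{equation}\label{eq:C2}
\sum_{A\text{ touched, level }q}\bar z_A^2\le|z-M_qz|^2\le v_{q-1}.
\end{equation}

Consider the tree of clusters at levels $q,\dots,Q$, with one extra vertex above the root. Send the signed flow $\one_D^\top z$ from each cluster $D$ to its parent. This flow is conserved except at the terminals, which are the level-$q$ clusters and the extra vertex. It is a sum of flows along paths between terminals, each crossing every edge in the direction of the total flow. Indeed, one can repeatedly follow the flow from one terminal to another and subtract the smallest value on the path.

Delete all paths that have a touched level-$q$ cluster as an endpoint. The remaining flow gives the cluster sums of a vector $w_q\in\mathcal L_q$, and $|\one_D^\top w_q|\le|\one_D^\top z|$ for every cluster $D$ at level $q$ or higher. As $R$ is a nonnegative combination of the $M_r$ with $r>p$,
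\[
w_q^\top Rw_q\le z^\top Rz\le1 .
\]
The deleted paths have total size at most $s_q\sum_{A\text{ touched}}|\bar z_A|$, and each changes at most two level-$q$ sums. By the Cauchy--Schwarz inequality and \eqref{eq:C2},
\[
|M_qz-w_q|^2\le\frac1{s_q}\Big(2s_q\sum_{A\text{ touched}}|\bar z_A|\Big)^2\le4n\,v_{q-1}.
\]
Since $z-M_qz$ is orthogonal to $M_qz-w_q$, it follows that $|z-w_q|^2\le5n\,v_{q-1}$.

Put $w_0=z$, $w_{p+1}=0$ and $z_q=w_q-w_{q+1}\in\mathcal L_q$ for $0\le q\le p$. Then $z=\sum_qz_q$. The preceding bounds give $|z_q|^2\le20n\,v_q$ and $z_q^\top Rz_q\le4$. Hence $z_q^\top R_qz_q\le24n$.

\subsection*{Step 3: Conclusion}
The definition of $C_q$ implies $(x^\top z_q)^2\le(x^\top C_qx)(z_q^\top R_qz_q)$. Because $\sum_qm_q^2\le4n^2/3$,
\[
(x^\top z)^2\le24n\Big(\sum_{q=0}^p(x^\top C_qx)^{1/2}\Big)^2\le32n^3\sum_{q=0}^p\frac{x^\top C_qx}{m_q^2}.
\]
By \eqref{eq:SJdual}, the supremum of the left side over the admissible $z$ is $x^\top\Sigma^Jx$. Together with \eqref{eq:C1}, this gives $\gamma(\Sigma^J)\ge1/(32(Q+1)n^3)$ for every $J$, and \eqref{eq:Gamma} completes the proof. \qed

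\end{document}
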